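\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\sP}{\mathsf{P}^1}
\newcommand{\sH}{\mathsf{H}^1}
\newcommand{\bP}{\mathbb{P}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\can}{x_{\mathrm{can}}}
\newcommand{\rd}{\mathrm{d}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\newtheorem{maincor}[mainth]{Corollary}
\renewcommand{\themainth}{\Alph{mainth}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\theenumi}{\roman{enumi}}
\numberwithin{equation}{section}

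\begin{document}

\title[Negative Lyapunov exponents and the Fatou bound]
{Approximation of negative Lyapunov exponents and the non-archimedean Fatou bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a separable rational map of degree $d>1$ over a complete and
algebraically closed non-archimedean field of any characteristic. We show that
a finite negative Lyapunov exponent of an ergodic measure, other than a
classical cycle, is approximated by the multipliers of exponentially many
attracting periodic points. We also compute the exponent of the harmonic measure
of an attracting basin from the multiplier and the critical points in the basin.

Together, these two results give:
\begin{itemize}
\item a proof of Rivera-Letelier's conjecture: if $f$ has finitely many
attracting cycles, then each of them has a critical point in its immediate
basin, so that there are at most $2d-2$ of them,
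\item the same alternative for the cycles whose characteristic exponent lies
below any given non-positive threshold,
\item in characteristic $0$, a refinement involving only critical points with
infinite orbit, which applies to postcritically finite maps over number fields.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d>1$. By a theorem of Fatou and Julia, the immediate basin of an
attracting cycle of a complex rational map contains a critical point. A complex
map of degree $d$ therefore has at most $2d-2$ attracting cycles. Both statements
can fail over a non-archimedean field: every cycle of $z^p$ is attracting over
$\mathbb{C}_p$. Rivera-Letelier conjectured in \cite{RL03} that the theorem
remains true for all maps with finitely many attracting cycles. The problem is
restated as open in \cite[Conjecture 1.5]{RL26}.

\medskip

In \cite{GOV}, Gauthier, Okuyama and Vigny approximate the Lyapunov exponent of
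the equilibrium measure of a non-archimedean rational map by the multipliers of
its periodic points. Their proof rests on an identity which writes the logarithm
of the derivative as the exponent, plus Green kernels with poles at the critical
points, plus a coboundary. It takes as an input a bound of Fatou type for the
number of strongly attracting cycles.

We run this argument in the opposite direction, and we replace the equilibrium
measure by the harmonic measure of one attracting basin. If the basin has no
critical point, the Green kernels disappear from the identity and the exponent is
negative. A negative exponent can only be approximated by attracting cycles. So
the conjecture follows from an approximation theorem which applies to this
measure and does not presuppose a Fatou bound.

\subsection*{Notations}
Throughout, $K$ is an algebraically closed field which is complete for a
non-trivial non-archimedean absolute value. Its characteristic and its residue
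characteristic are arbitrary. We write $\bP=\bP(K)$ for the set of classical
points, $\sP$ for the Berkovich projective line, and $\sH:=\sP\setminus\bP$.

The map $f\in K(z)$ has degree $d$ and is separable; for an inseparable map every
point is critical. We let $\Crit(f)\subset\bP$ be the set of critical points and
$m_c$ the order of vanishing of the derivative at $c$, so that $\sum_c m_c=2d-2$.
A \emph{cycle} is a periodic orbit in $\bP$, and $\Fix(f^n)\subset\bP$ is the set
of classical fixed points of $f^n$. The \emph{characteristic exponent} of
$z\in\Fix(f^n)$ is
\[\chi(z):=\frac1n\log|(f^n)'(z)|\in[-\infty,+\infty),\]
and the cycle of $z$ is \emph{attracting} if $\chi(z)<0$. Its \emph{immediate
basin} is then the union of those components of its basin of attraction in $\sP$
which meet the cycle.

A type II point fixed by $f^n$ is an \emph{inseparable periodic point} if the
reduction of $f^n$ at that point is inseparable. A \emph{measure} is a Radon
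probability measure on $\sP$, and ergodic measures are understood to be
invariant. The \emph{Lyapunov exponent} of an invariant measure $\nu$ is
\[L(f,\nu):=\int_{\sP}\log f^\#\,\rd\nu\in[-\infty,+\infty),\]
where $f^\#$ is the chordal derivative.

\subsection{Approximation of negative Lyapunov exponents}

Our first result is the approximation theorem.

\begin{mainth}\label{tm:approx}
Let $\nu$ be an ergodic measure which is not carried by a cycle in $\bP$ and
satisfies $-\infty<L(f,\nu)<0$. Then there is $\kappa>0$ with the following
property. For every $\varepsilon>0$ and infinitely many $n$, the map $f^n$ has an
inseparable fixed point and
\[\#\bigl\{z\in\Fix(f^n):\ |\chi(z)-L(f,\nu)|\le\varepsilon\bigr\}\ge e^{\kappa n}.\]
If $\nu$ is mixing, this holds for all large $n$.
\end{mainth}

For the equilibrium measure in characteristic $0$, approximation by multipliers
is due to Szpiro--Tucker \cite{ST} over number fields and to Okuyama \cite{Ok} in
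general, and the locally uniform version is \cite[Theorem A]{GOV}. These proofs
use that the measure is totally invariant. The harmonic measure of a basin is
usually not, and we use a closing lemma in the spirit of Katok's \cite{Ka}
instead. As a result, we obtain no explicit error term. We rely on the link
between negative exponents and inseparability found by Favre and
Rivera-Letelier \cite{FRL}.

\subsection{The Lyapunov exponent of an attracting basin}

Let $a\in\bP$ be an attracting fixed point with multiplier $\lambda\ne0$, and let
$\cA$ be its immediate basin. We denote by $G$ the Green function of $\cA$ with
pole at $a$, and by $\omega$ the harmonic measure on $\partial\cA$ seen from $a$.
Both are constructed in Section~\ref{sec:basin}.

\begin{mainth}\label{tm:basin}
The measure $\omega$ is invariant and mixing, it has no atom in $\bP$, and
\[L(f,\omega)=\log|\lambda|+\sum_{c\in\Crit(f)\cap\cA}m_c\,G(c).\]
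\end{mainth}

This is the counterpart for one basin of the identity used in \cite{GOV}. Over
$\mathbb{C}$, the study of the harmonic measure of a basin as an invariant
measure, and formulas of this kind for its exponent, go back to Przytycki
\cite{Pr85}. In that setting the left-hand side is never negative \cite{Pr93}.

\subsection{Applications to the number of attracting cycles}

The main result of the article is the following.

\begin{mainth}\label{tm:fatou}
Let $a$ be a point of an attracting cycle of period $q$ whose immediate basin
contains no critical point. Then the boundary of this immediate basin contains an
inseparable periodic point. Moreover, there is $\kappa>0$ such that, for every
$\varepsilon>0$ and every large multiple $n$ of $q$,
\[\#\bigl\{z\in\Fix(f^n):\ |\chi(z)-\chi(a)|\le\varepsilon\bigr\}\ge e^{\kappa n}.\]
\end{mainth}

Rivera-Letelier \cite{RL03} showed that the immediate basin of a fixed point is
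either a disk or of Cantor type, and that at most $d-1$ cycles have basins of
Cantor type. He also showed that an inseparable periodic point produces
infinitely many attracting cycles \cite{RL05}. The boundary of a disk basin
without critical points is such a point. This gives the bound $3d-3$ for maps
with finitely many attracting cycles. The missing step, singled out in
\cite{RL26}, was the first assertion of Theorem~\ref{tm:fatou} for basins of
Cantor type.

\begin{maincor}[Rivera-Letelier's conjecture]\label{cor:conj}
The following assertions are equivalent:
\begin{enumerate}
\item $f$ has finitely many attracting cycles,
\item $f$ has at most $2d-2$ attracting cycles,
\item the immediate basin of every attracting cycle contains a critical point,
\item $f$ has no inseparable periodic point,
\item every ergodic measure with finite negative exponent is carried by a cycle
in $\bP$.
\end{enumerate}
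Furthermore, for every $f$ and every $s\le0$, the number of cycles with
characteristic exponent less than $s$ is either infinite or at most $2d-2$.
\end{maincor}

Benedetto, Ingram, Jones and Levy \cite{BIJL} proved that a cycle attracts a
critical point if its multiplier is small enough in terms of $d$, $K$ and the
period. Their result covers all attracting cycles when the residue characteristic
is $0$ or larger than $d$. Rivera-Letelier \cite{RL26} found a sharp condition of
this kind. In small residue characteristic, such conditions say nothing about
weakly attracting cycles. Corollary~\ref{cor:conj} gives instead a threshold
attached to each map: a cycle attracts a critical point as soon as its exponent
is negative and is not a limit of exponents of distinct cycles.

\subsection{Applications in characteristic $0$ and over number fields}

In characteristic $0$, the critical points which land on the cycle can be
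disregarded, as in \cite{BIJL} and in Epstein's form of the Fatou--Shishikura
inequality \cite{Ep}.

\begin{mainth}\label{tm:tails}
Assume that $K$ has characteristic $0$. Consider an attracting cycle with
non-zero multiplier, and suppose that every critical point in its immediate basin
has a finite orbit. Then the boundary of this immediate basin contains an
inseparable periodic point, and $f$ has infinitely many attracting cycles.
\end{mainth}

In particular, let $f$ be a postcritically finite map over a number field and let
$v$ be a finite place. Then the number of cycles whose multiplier satisfies
$0<|\lambda|_v<1$ is either zero or infinite.

\subsection*{Structure of the paper}
Section~\ref{sec:back} collects the facts we need on the Berkovich line and on
the chordal derivative. Theorem~\ref{tm:approx} is proved in
Section~\ref{sec:approx} and Theorem~\ref{tm:basin} in Section~\ref{sec:basin}.
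Section~\ref{sec:appl} contains the proofs of the applications and an example.

\section{Background and key estimates}\label{sec:back}

\subsection{The Berkovich projective line and rational maps}

We refer to \cite{BR,Be} for the facts recalled here. The space $\sP$ is a
compact tree. A subset is connected if and only if it contains the segment
$[x,y]$ between any two of its points. A \emph{direction} at $x$ is a component
of $\sP\setminus\{x\}$.

Let $\can$ be the Gauss point. We write $\langle x,y\rangle\le1$ for the chordal
distance on $\bP$ and for its extension to $\sP$, the generalized Hsia kernel
with respect to $\can$. This kernel is separately continuous, and
$\langle\can,\cdot\rangle\equiv1$. The function $\diam(x):=\langle x,x\rangle$ is
upper semicontinuous and vanishes exactly on $\bP$. The hyperbolic metric
\[\rho(x,y):=\log\frac{\langle x,y\rangle^2}{\diam(x)\diam(y)}\]
makes $\sH$ a complete metric tree. Its topology is finer than that of $\sP$, and
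its balls are Borel subsets of $\sP$. Type II points are dense in every
non-trivial segment. We write $\ell(I)$ for the length of a segment $I\subset\sH$.

A non-constant rational map $g$ acts on $\sP$. This action is continuous, open
and finite, it preserves the types of points, and it has the following
properties.
\begin{itemize}
\item[(R1)] Every segment of $\sH$ is a finite union of segments on each of which
$g$ is injective and multiplies $\rho$ by an integer between $1$ and $\deg g$.
\item[(R2)] The map $g$ induces a surjection from the directions at $x$ to the
directions at $g(x)$.
\item[(R3)] If $x$ is of type II, choose coordinates in which $x$ and $g(x)$ are
the Gauss point. The map in (R2) is then the reduction $\tilde g$, which is not
constant, and the factor in (R1) in a direction $\zeta$ at $x$ is
$\deg_\zeta\tilde g$.
\item[(R4)] If $x\in\sH$ is fixed by $g$ and the factor in (R1) is larger than
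$1$ in some direction at $x$, then $x$ is of type II \cite[Theorem 8.7]{Be}.
\end{itemize}

\begin{lemma}\label{lm:lift}
Let $I\subset\sH$ be a non-trivial segment starting at $g(x)$, and let $v$ be a
direction at $x$ which is sent to the direction of $I$. Then there is a segment
starting at $x$ in the direction $v$ which $g$ maps homeomorphically onto $I$.
\end{lemma}

\begin{proof}
Parametrize $I$ by arclength. A continuous lift of an initial part of $I$ is
injective. It thus describes a segment, and it is $1$-Lipschitz by (R1). By (R1)
and (R2), a lift exists near $0$ in the direction $v$, and a lift on $[0,s]$ with
$s<\ell(I)$ extends to a longer interval. A lift on $[0,s)$ extends to $[0,s]$
because $\rho$ is complete. A maximal lift is therefore defined on $[0,\ell(I)]$.
\end{proof}

\subsection{The chordal derivative and inseparability}

Let $\cO_K$ be the valuation ring and $\|\cdot\|$ the maximum norm on $K^2$. Let
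$F$ be a \emph{minimal lift} of $f$, that is, a homogeneous lift whose
coefficients have maximal absolute value $1$. Then
$|\Res F|\le\|F(X)\|\le1$ whenever $\|X\|=1$. Write
\[F(X)\wedge F(Y)=(X\wedge Y)\,R(X,Y),\qquad W(X):=R(X,X).\]
The polynomials $R$ and $W$ have coefficients in $\cO_K$. Up to sign, $W$ is the
homogeneous Wronskian of $F$. It has degree $2d-2$ and vanishes to order $m_c$ at
each critical point $c$. If $X$ represents $x\in\bP$, then
\begin{equation}\label{eq:chordal}
f^\#(x)=\frac{|W(X)|\cdot\|X\|^2}{\|F(X)\|^2}.
\end{equation}
This function extends continuously to $\sP$ and satisfies the chain rule. In an
affine coordinate,
\begin{equation}\label{eq:affine}
\log f^\#=\log|f'|+2\log\langle f(\cdot),\infty\rangle-2\log\langle\cdot,\infty\rangle .
\end{equation}

\begin{lemma}\label{lm:local}
Let $0<\eta<1$ and let $x,y\in\bP$ satisfy
$\langle x,y\rangle\le\eta|\Res F|^2$. Then
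\[\langle f(x),f(y)\rangle\le\max\{f^\#(x),\eta\}\cdot\langle x,y\rangle .\]
\end{lemma}

\begin{proof}
Choose representatives with $\|X\|=\|Y\|=1$ and $\|X-Y\|=\langle x,y\rangle$.
Since $\|F(X)-F(Y)\|\le\langle x,y\rangle<|\Res F|$, we have
$\|F(Y)\|=\|F(X)\|$. Also $|R(X,Y)|\le\max\{|W(X)|,\langle x,y\rangle\}$.
Dividing by $\|F(X)\|^2\ge|\Res F|^2$ and using \eqref{eq:chordal} gives the
estimate.
\end{proof}

As in \cite{FRL}, we measure inseparability by the function
\begin{equation}\label{eq:theta}
\theta_f:=\log\diam\circ f-\log\diam-\log f^\#\quad\text{on }\sH .
\end{equation}
We write $\theta$ for $\theta_f$. For a function $\varphi$ we set
$S_n\varphi:=\sum_{j=0}^{n-1}\varphi\circ f^j$. By the chain rule,
$\theta_{g\circ h}=\theta_g\circ h+\theta_h$, so that $\theta_{f^n}=S_n\theta$.
The function $\theta_h$ vanishes when $h$ is affine or $h(z)=1/z$, hence for all
M\"obius maps. So $\theta$ is unchanged by separate changes of coordinates in the
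source and in the target.

\begin{lemma}\label{lm:theta}
The function $\theta$ is Borel measurable, non-negative and $5d$-Lipschitz for
$\rho$. Moreover:
\begin{enumerate}
\item at a type II point $x$, we have $\theta(x)>0$ if and only if the reduction
of $f$ at $x$ is inseparable,
\item if $\theta>0$ on a segment $I\subset\sH$ on which $f$ is injective, then
$\ell(f(I))\ge2\ell(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Measurability is clear from \eqref{eq:theta}. Each function
$\log\langle\cdot,c\rangle$ with $c\in\bP$ is $1$-Lipschitz. Factoring $W$ and
the components of $F$ in \eqref{eq:chordal}, we see that $\log f^\#$ is
$(4d-2)$-Lipschitz. Since $\log\diam=-\rho(\cdot,\can)$ and $f$ is $d$-Lipschitz,
$\theta$ is $5d$-Lipschitz.

Let $x$ be of type II. We may assume $x=f(x)=\can$. Then $\theta(x)=-\log|W|\ge0$,
where $|W|$ is the largest absolute value of a coefficient of $W$. The reduction
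of $W$ is, up to sign, the Wronskian of $\tilde f$ times the square of the common
factor of the components of $\tilde F$. It vanishes exactly when $\tilde f$ is
inseparable. This proves (i), and $\theta\ge0$ follows by density.

All local degrees of an inseparable map are at least $2$. Each piece of $I$ given
by (R1) has a type II point in its interior, so (ii) follows from (i) and (R3).
\end{proof}

\subsection{Green functions of simple domains}

We recall some potential theory from \cite[Chapters 5, 7, 9 and 10]{BR}. We
choose the sign of the Laplacian so that
$\Delta\log\langle\cdot,z\rangle=\delta_z-\delta_{\can}$. The Laplacian is a local
operator and satisfies $\Delta(u\circ f)=f^*\Delta u$. A continuous real function
is \emph{harmonic} on an open set if its Laplacian vanishes there.

A \emph{simple domain} is a connected open set whose boundary is a non-empty
finite set of type II points. If $X$ is a simple domain, so is each component
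$X'$ of $f^{-1}(X)$, and we have $f(X')=X$ and $f(\partial X')=\partial X$.
\begin{itemize}
\item[(P1)] Let $U\ne\sP$ be open. If $u$ is continuous on $\overline U$ and
harmonic on $U$, then $u\le\max_{\partial U}u$ on $U$.
\item[(P2)] Let $X$ be a simple domain and $z\in X$. There is a unique function
$G_X(\cdot,z)$ on $\sP$, positive on $X$ and zero elsewhere, such that
$G_X(\cdot,z)+\log\langle\cdot,z\rangle$ extends to a continuous real function
and $\omega_{X,z}:=\delta_z+\Delta G_X(\cdot,z)$ is a probability measure on
$\partial X$. Every function on $\partial X$ has a unique continuous extension
$u$ to $\overline X$ which is harmonic on $X$, and $u(z)=\int u\,\rd\omega_{X,z}$.
\item[(P3)] The potential $U_m(z):=\int\log\langle x,z\rangle\,\rd m(x)$ of a
measure $m$ satisfies $\Delta U_m=m-\delta_{\can}$. If $u$ is a continuous real
function with the same Laplacian, then $U_m-u$ is constant. If the potentials of
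a sequence of measures are continuous and converge uniformly, then the measures
converge weakly, and the potential of the limit is the limit of the potentials.
\item[(P4)] The equilibrium measure $\mu_f$ has a continuous real potential and
gives no mass to basins of attraction.
\end{itemize}

\section{Approximation of negative Lyapunov exponents}\label{sec:approx}

We prove the following more precise form of Theorem~\ref{tm:approx}.

\begin{theorem}\label{tm:approx1}
Let $\nu$ be as in Theorem~\ref{tm:approx}. There is $\kappa>0$ such that the
following holds for every $\varepsilon>0$ and infinitely many $n$, and for all
large $n$ if $\nu$ is mixing. The map $f^n$ has an inseparable fixed point $y$
with
\[\Bigl|\frac1nS_n\theta(y)+L(f,\nu)\Bigr|\le\varepsilon,\]
and at least $e^{\kappa n}$ points $z\in\Fix(f^n)$ satisfy
$\chi(z)=-\frac1nS_n\theta(y)$. If $\supp\nu\subset\partial\cA$ for the immediate
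basin $\cA$ of an attracting fixed point, then one can take $y\in\partial\cA$.
\end{theorem}

\subsection{Measures with a negative exponent}

The first two assertions of the next lemma can be found in \cite{FRL}; see
\cite{Pr93} for the complex case. We give the short proofs.

\begin{lemma}\label{lm:negative}
Let $\nu$ be as in Theorem~\ref{tm:approx}. Then $\nu(\sH)=1$ and
$\int\theta\,\rd\nu=-L(f,\nu)$. Moreover, $\supp\nu\cap\sH$ is separable for
$\rho$.
\end{lemma}

\begin{proof}
The Borel set $\bP$ is totally invariant, so its mass is $0$ or $1$. Suppose that
it is $1$. By inner regularity, $\nu$ is then carried by a countable union of
compact subsets of $\bP$, which is separable for the chordal distance. Hence
almost every point is recurrent. Choose $0<\eta<1$ so small that
$\varphi:=\log\max\{f^\#,\eta\}$ has a negative integral. By Birkhoff's theorem,
$S_n\varphi(x)\to-\infty$ for almost every $x$.

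Fix a recurrent point $x$ with this property. Choose $s\in|K^*|$ such that
$se^{S_n\varphi(x)}\le\eta|\Res F|^2$ for all $n\ge0$, and let $D$ be the closed
disk of radius $s$ about $x$ in $\bP$. By Lemma~\ref{lm:local} and induction,
$f^n(D)$ lies within distance $se^{S_n\varphi(x)}$ of $f^n(x)$. By recurrence,
some $f^n$ maps $D$ into the disk of radius $s/2$ about $x$. The Schwarz lemma
shows that $f^n$ is a contraction of $D$. The orbit of $x$ thus converges to a
cycle, and $x$ belongs to this cycle since it is recurrent. There are countably
many cycles, so the ergodic measure $\nu$ is carried by one of them. This is
excluded, and $\nu(\sH)=1$.

The function $u:=\log\diam$ is finite almost everywhere and $\nu$ is invariant,
so $(u\circ f^n-u)/n$ tends to $0$ in measure. By \eqref{eq:theta},
\[\frac1nS_n\theta+\frac1nS_n\log f^\#=\frac1n(u\circ f^n-u).\]
Birkhoff's theorem, applied to $\theta\ge0$ and to $\log f^\#\in L^1(\nu)$, gives
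$\int\theta\,\rd\nu=-L(f,\nu)$.

Finally, for $y\in\sP$ let $B_y$ be the set of $x$ with $y\in[\can,x]$. Two such
sets are nested or disjoint. Hence $T_k:=\{y:\nu(B_y)\ge1/k\}$ lies in a union of
at most $k$ segments, and $T_k\cap\sH$ is separable for $\rho$. Let
$x\in\supp\nu\cap\sH$. For every $y\in[\can,x)$ the set $B_y$ is a neighborhood
of $x$, so $y\in\bigcup_kT_k$. Thus $x$ is in the $\rho$-closure of
$\sH\cap\bigcup_kT_k$.
\end{proof}

\subsection{A closing lemma}

Near a point where $\theta>0$, the map $f$ expands the metric $\rho$. This is
enough to close an almost periodic orbit.

\begin{lemma}\label{lm:closing}
Let $x\in\sH$, $n\ge1$ and $r>0$ satisfy $\rho(x,f^n(x))\le r$ and
$\theta(x)>5dr$. Then $f^n$ has an inseparable fixed point $y$ such that
\[\rho(f^j(x),f^j(y))\le2r\quad\text{for }0\le j\le n .\]
If $x\in\partial\cA$ for the immediate basin $\cA$ of an attracting fixed point,
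then one can take $y\in\partial\cA$.
\end{lemma}

\begin{proof}
Let $B$ be the closed $\rho$-ball of radius $r$ about $x$. By
Lemma~\ref{lm:theta}, $\theta>0$ on $B$. If $f^n(x)=x$, set $y:=x$. Otherwise set
$x_{-1}:=f^n(x)$, $x_0:=x$ and $I_0:=[x_{-1},x_0]$. By Lemma~\ref{lm:lift} and
(R2), we can choose inductively segments $I_{k+1}=[x_k,x_{k+1}]$ which $f^n$ maps
homeomorphically onto $I_k$, with $f^n(x_{k+1})=x_k$. By (R1),
\begin{equation}\label{eq:lengths}
\ell(I_{k+1})\le\ell(f^j(I_{k+1}))\le\ell(I_k)\quad\text{for }0\le j\le n .
\end{equation}

We claim that $\ell(I_k)\le2^{-k}r$ for all $k\ge0$. This is true for $k=0$.
Suppose that it holds up to the index $k$. Then $\rho(x,x_k)\le(1-2^{-k})r$, and
$\ell(I_{k+1})\le2^{-k}r$ by \eqref{eq:lengths}. Hence $I_{k+1}\subset B$.
Lemma~\ref{lm:theta}(ii) now gives
$2\ell(I_{k+1})\le\ell(f(I_{k+1}))\le\ell(I_k)$, and the claim follows.

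The sequence $(x_k)$ therefore converges for $\rho$ to a point $y\in B$, which is
fixed by $f^n$. By \eqref{eq:lengths},
\[\rho(f^j(x),f^j(y))\le\sum_{k\ge0}\ell(f^j(I_{k+1}))\le\sum_{k\ge0}\ell(I_k)\le2r .\]
In both cases $\theta>0$ near $y$, so $f^n$ expands short segments issued from
$y$ by a factor at least $2$. By (R4), $y$ is of type II. It is inseparable
because $\theta_{f^n}(y)\ge\theta(y)>0$.

Suppose now that $x\in\partial\cA$. As $\cA$ is a component of an open totally
invariant set and $f(\cA)\subset\cA$, we have $f(\partial\cA)\subset\partial\cA$.
In particular $x_{-1}\in\partial\cA$. As $\cA$ is connected, the interior of a
segment with endpoints in $\overline\cA$ lies in $\cA$, and at each
$w\in\partial\cA$ a single direction $v(w)$ contains $\cA$. The map $f^n$ sends
$v(w)$ to $v(f^n(w))$.

Assume that $x_{k-1},x_k\in\partial\cA$. Then $I_k$ starts in the direction
$v(x_{k-1})$, so we may choose $I_{k+1}$ in the direction $v(x_k)$. The interior
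of $I_{k+1}$ is connected, meets $\cA$, and is mapped into $\cA$ by $f^n$. It is
thus contained in $\cA$, and $x_{k+1}\in\overline\cA$. Since
$f^n(x_{k+1})=x_k\notin\cA$, we get $x_{k+1}\in\partial\cA$. By induction all the
$x_k$ belong to the closed set $\partial\cA$, and so does $y$.
\end{proof}

\subsection{Counting the classical periodic points}

The next lemma is a quantitative form of Rivera-Letelier's observation
\cite{RL05} that inseparable periodic points produce attracting cycles.

\begin{lemma}\label{lm:count}
Let $y$ be a type II fixed point of $f^n$, and suppose that $\theta(f^j(y))>0$
for $k\ge1$ indices $j\in\{0,\dots,n-1\}$. Then at least $2^k-3dn$ points
$z\in\Fix(f^n)$ satisfy $\log|(f^n)'(z)|=-S_n\theta(y)$.
\end{lemma}

\begin{proof}
Choose M\"obius maps $h_j$ with $h_j(f^j(y))=\can$ and $h_n=h_0$. The maps
$f_j:=h_{j+1}\circ f\circ h_j^{-1}$ fix $\can$, and
$g:=f_{n-1}\circ\dots\circ f_0$ is conjugate to $f^n$. Let $F_j$ be a minimal
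lift of $f_j$ and let $W_j$ be its Wronskian, so that $|W_j|=e^{-\theta(f^j(y))}$.

Call a residue class \emph{bad for $f_j$} if it contains a zero of $W_j$ or is a
common zero of the components of $\tilde F_j$. There are at most $3d$ such
classes. If $\zeta$ is not bad, then $f_j$ maps the class $\zeta$ into the class
$\tilde f_j(\zeta)$, and \eqref{eq:chordal} gives $f_j^\#=|W_j|$ on $\zeta$.

Let $N$ and $N_s$ be the degree and the separable degree of
$\tilde g=\tilde f_{n-1}\circ\dots\circ\tilde f_0$. At least $k$ factors are
inseparable, so $N\ge2^kN_s$. Since $\tilde g'=0$, the map $\tilde g$ has $N+1$
distinct fixed points. A point has at most $N_s$ preimages under each partial
composition $\tilde f_{j-1}\circ\dots\circ\tilde f_0$. Hence all but at most
$3dnN_s$ of these fixed points $\zeta$ have the property that, for every $j$, the
class $\tilde f_{j-1}\circ\dots\circ\tilde f_0(\zeta)$ is not bad for $f_j$. This
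leaves at least $2^k-3dn$ classes.

Let $\zeta$ be one of them. The form
$(F_{n-1}\circ\dots\circ F_0)(X)\wedge X$ has coefficients in $\cO_K$. Its
reduction is non-zero, because $\tilde g$ is not the identity, and it vanishes at
$\zeta$. So $g$ has a fixed point $z$ in the class $\zeta$. By the chain rule,
$|g'(z)|=g^\#(z)=\prod_j|W_j|=e^{-S_n\theta(y)}$.
\end{proof}

\subsection{The end of the proof of Theorem~\ref{tm:approx1}}

By Lemma~\ref{lm:negative}, there is $\tau>0$ such that
$\beta:=\nu(\{\theta>\tau\})>0$. Set $\kappa:=\frac13\beta\log2$. Given
$\varepsilon>0$, choose $r>0$ with $10dr\le\min\{\tau,\varepsilon/2\}$. The set
$\supp\nu\cap\{\theta>\tau\}$ is covered by countably many $\rho$-balls of radius
$r/2$. It therefore contains a Borel set $E$ of positive measure and of
$\rho$-diameter at most $r$.

Let $Y_n$ be the set of $x\in\sH$ such that
\[\Bigl|\frac1nS_n\theta(x)+L(f,\nu)\Bigr|\le\frac\varepsilon2
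\quad\text{and}\quad
\#\{0\le j<n:\theta(f^j(x))>\tau\}\ge\frac{\beta n}2 .\]
By Birkhoff's theorem and Lemma~\ref{lm:negative}, $\nu(Y_n)\to1$. By ergodicity,
\[\nu(E\cap f^{-n}(E))\ge\tfrac12\nu(E)^2\]
for infinitely many $n$, and for all large $n$ if $\nu$ is mixing. For every
large $n$ of this kind we can pick $x\in E\cap f^{-n}(E)\cap Y_n$.

Lemma~\ref{lm:closing} applies to $x$ and gives an inseparable fixed point $y$ of
$f^n$. If $\supp\nu\subset\partial\cA$, then $x\in\partial\cA$ and we take
$y\in\partial\cA$. By Lemma~\ref{lm:theta},
\[|\theta(f^j(y))-\theta(f^j(x))|\le10dr\quad\text{for }0\le j<n .\]
This gives the required estimate on $S_n\theta(y)$. It also shows that
$\theta(f^j(y))>0$ for at least $\beta n/2$ indices. Lemma~\ref{lm:count} then
provides at least $2^{\beta n/2}-3dn$ points $z\in\Fix(f^n)$ with
$\chi(z)=-\frac1nS_n\theta(y)$. For large $n$ this number exceeds $e^{\kappa n}$.
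\qed

\section{The harmonic measure of an attracting basin}\label{sec:basin}

In this section, $a\in\bP$ is an attracting fixed point with multiplier
$\lambda\ne0$ and immediate basin $\cA$. Since $a$ is a simple fixed point, $f$
has another fixed point, and that point is not in $\cA$. Conjugation changes
$\log f^\#$ by the coboundary of a continuous real function, so it preserves
Lyapunov exponents. We may thus assume that $\infty\notin\cA$. Then $f$ has no
pole in $\cA$.

\subsection{The Green function of the basin}

Let $X_0$ be a small open disk about $a$ with a type II boundary point. We choose
it so that $f(\overline{X_0})\subset X_0$ and all its points converge to $a$. Let
$X_n$ be the component of $f^{-n}(X_0)$ containing $a$. It is a simple domain,
$X_{n+1}$ is a component of $f^{-1}(X_n)$, and
\[\overline{X_n}\subset X_{n+1},\qquad \cA=\bigcup_{n\ge0}X_n .\]
For $z\in\cA$ and $n$ large we write $G_n(\cdot,z):=G_{X_n}(\cdot,z)$ and
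$\omega_{n,z}:=\omega_{X_n,z}$. By (P1), $G_n(\cdot,z)$ increases with $n$. We
denote its limit by $G(\cdot,z)$.

\begin{proposition}\label{prop:green}
For every $z\in\cA$, the functions $G_n(\cdot,z)+\log\langle\cdot,z\rangle$
converge uniformly on $\sP$. The measures $\omega_{n,z}$ converge to a measure
$\omega_z=\delta_z+\Delta G(\cdot,z)$ supported in $\partial\cA$. We have
$f_*\omega_z=\omega_{f(z)}$, and $\omega_z=\omega_a$ whenever $z\in X_0$.
\end{proposition}

\begin{proof}
By (P3) and (P4), the function $U_{\mu_f}-\log\langle\cdot,z\rangle-G_n(\cdot,z)$
is harmonic on $X_n$. It is at least $\min U_{\mu_f}$ on $\partial X_n$, hence on
$X_n$. So $G(\cdot,z)$ is finite away from $z$.

Next, let $z,z'\in X_m$. There is a constant $C$ such that, for all $n>m$,
\begin{equation}\label{eq:harnack}
G_n(\cdot,z)\le C\,G_n(\cdot,z')\quad\text{on }\sP\setminus X_m .
\end{equation}
Indeed, on the finite set $\partial X_m$ we have
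$G_n(\cdot,z)\le G(\cdot,z)<\infty$ and
$G_n(\cdot,z')\ge G_{m+1}(\cdot,z')>0$. Both functions vanish outside $X_n$, so
we can apply (P1) on $X_n\setminus\overline{X_m}$.

For $x\in X_{n+1}$ we have
\[G_n(f(x),a)=\sum_{b\in f^{-1}(a)\cap X_{n+1}}\deg_bf\cdot G_{n+1}(x,b),\]
since the difference is harmonic on $X_{n+1}$ and vanishes on its boundary.
Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:pullback}
G(f(x),a)=\sum_{b\in f^{-1}(a)\cap\cA}\deg_bf\cdot G(x,b)\quad\text{for }x\in\cA .
\end{equation}
The sum contains a term with $b\ne a$. Otherwise, as $\deg_af=1$, the function
$G(\cdot,a)$ would be constant along orbits. This is impossible, because it is
finite on $\partial X_0$ and tends to $+\infty$ at $a$.

Choose $m$ such that $X_m$ contains this point $b$. By \eqref{eq:harnack} and
\eqref{eq:pullback}, there is $\eta>0$ with
\[G(f(x),a)\ge(1+\eta)\,G(x,a)\quad\text{for }x\in\cA\setminus X_m .\]
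Since $f(\partial X_{n+1})=\partial X_n$, the numbers
$\max_{\partial X_n}G(\cdot,a)$ tend to $0$. By \eqref{eq:harnack}, so do the
numbers $\varepsilon_n:=\max_{\partial X_n}G(\cdot,z)$ for every $z\in\cA$. For
$N>n$, we apply (P1) on $X_n$ and on $X_N\setminus\overline{X_n}$, and find
\[0\le G_N(\cdot,z)-G_n(\cdot,z)\le\varepsilon_n\quad\text{on }\sP\setminus\{z\}.\]
This proves the uniform convergence. The convergence of the measures follows from
(P3). The limit is supported in $\overline\cA\setminus X_m$ for every $m$, hence
in $\partial\cA$.

Let $u$ be continuous on $\overline{X_n}$ and harmonic on $X_n$. Then $u\circ f$
is harmonic on $X_{n+1}$, and (P2) gives
\[\int u\circ f\,\rd\omega_{n+1,z}=u(f(z))=\int u\,\rd\omega_{n,f(z)}.\]
The values of $u$ on $\partial X_n$ are arbitrary, so
$f_*\omega_{n+1,z}=\omega_{n,f(z)}$. Finally, $\partial X_0$ is a single point,
so $u$ is constant on $X_0$ by (P1). Hence $\omega_{n,z}=\omega_{n,a}$ for
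$z\in X_0$. The last two assertions follow in the limit.
\end{proof}

We set $G:=G(\cdot,a)$ and $\omega:=\omega_a$. The function $G$ is positive on
$\cA$ and zero elsewhere, and the measure $\omega$ is invariant.

\begin{lemma}\label{lm:mixing}
The measure $\omega$ is mixing.
\end{lemma}

\begin{proof}
Fix $m\ge0$. For a family of real numbers $\sigma=(\sigma_z)_{z\in\partial X_m}$,
set $u_\sigma:=\sum_z\sigma_zG(\cdot,z)$. This function is continuous, vanishes
outside $\cA$, and is harmonic on $\cA\setminus\partial X_m$. If it vanishes on
$\partial X_m$, then it is zero by (P1), and taking its Laplacian gives
$\sigma=0$. The linear map $\sigma\mapsto u_\sigma|_{\partial X_m}$ is thus
injective, hence bijective.

Let $B$ be a component of $\sP\setminus X_m$. It contains a single point $x_B$ of
$\partial X_m$. Choose $\sigma$ such that $u_\sigma(x_B)=G(x_B)$ and $u_\sigma=0$
at the other points of $\partial X_m$. By (P1), $u_\sigma=G$ on $B$, and
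$u_\sigma=0$ on the other components of $\sP\setminus X_m$. We take Laplacians on
the open set $\sP\setminus\overline{X_m}$, which contains $\partial\cA$, and get
\[\mathbf 1_B\,\omega=\sum_{z\in\partial X_m}\sigma_z\,\omega_z .\]
In particular $\sum_z\sigma_z=\omega(B)$. For $n>m$ and $z\in\partial X_m$, we
have $f^n(z)\in X_0$, so $f^n_*\omega_z=\omega$ by Proposition~\ref{prop:green}.
It follows that
\begin{equation}\label{eq:indep}
\omega(B\cap f^{-n}(E))=\omega(B)\,\omega(E)
\end{equation}
for every Borel set $E$ and every $n>m$.

As $m$ varies, the sets $B\cap\partial\cA$ form nested finite partitions of
$\partial\cA$ into open and closed sets. They separate points, because the
segment between two points of $\partial\cA$ meets some $X_m$. By the
Stone--Weierstrass theorem, their indicator functions span a dense subspace of
$L^1(\omega)$. So \eqref{eq:indep} implies that $\omega$ is mixing.
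\end{proof}

\subsection{Jensen's formula and the proof of Theorem~\ref{tm:basin}}

\begin{lemma}\label{lm:jensen}
For every non-zero $h\in K(z)$, the function $\log|h|$ is $\omega$-integrable. If
$h(a)\notin\{0,\infty\}$, then
\[\int\log|h|\,\rd\omega=\log|h(a)|+\sum_{c\in\cA\cap\bP}\ord_c(h)\,G(c).\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:green} and (P3), there is a constant $C$ with
$U_\omega=G+\log\langle\cdot,a\rangle+C$. This function is finite everywhere, so
$\log\langle\cdot,c\rangle$ is integrable for every $c\in\bP$. Now write
$\log|h|=C'+\sum_c\ord_c(h)\log\langle\cdot,c\rangle$. Since
$\sum_c\ord_c(h)=0$, integration gives
\[\int\log|h|\,\rd\omega
=C'+\sum_c\ord_c(h)\log\langle c,a\rangle+\sum_c\ord_c(h)\,G(c),\]
and the first two terms add up to $\log|h(a)|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:basin}]
We have seen that $\omega$ is invariant and mixing. It has no atom in $\bP$
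because its potential is finite. By invariance, the last two terms of
\eqref{eq:affine} have opposite and finite integrals. Hence
$L(f,\omega)=\int\log|f'|\,\rd\omega$. The function $f'$ has no pole in $\cA$, its
zeros in $\cA$ are the critical points $c$, with order $m_c$, and $f'(a)=\lambda$.
We conclude by Lemma~\ref{lm:jensen}.
\end{proof}

\section{Applications to attracting cycles}\label{sec:appl}

\subsection{Proof of Theorem~\ref{tm:fatou}}

Let $\cA$ be the component of the immediate basin which contains $a$. It is the
immediate basin of the fixed point $a$ of $f^q$. By the chain rule, $f^q$ has no
critical point in $\cA$. In particular, the multiplier $\lambda$ of the cycle is
not zero. Let $\omega$ be the harmonic measure of $\cA$ seen from $a$. By
Theorem~\ref{tm:basin}, it is mixing for $f^q$, it is not carried by a cycle in
$\bP$, and
\[L(f^q,\omega)=\log|\lambda|=q\,\chi(a)\in(-\infty,0).\]
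Since $\supp\omega\subset\partial\cA$, Theorem~\ref{tm:approx1} applied to $f^q$
and $\omega$ gives both assertions. \qed

\subsection{Proof of Corollary~\ref{cor:conj}}

Distinct attracting cycles have disjoint basins, and there are at most $2d-2$
critical points. So (iii) implies (ii), which implies (i).

Suppose that $f^n$ has an inseparable fixed point $y$, and let $\nu$ be the
invariant measure on its orbit. By \eqref{eq:theta} and Lemma~\ref{lm:theta},
$L(f,\nu)=-\frac1nS_n\theta(y)$ is finite and negative. Theorem~\ref{tm:approx}
then provides infinitely many attracting cycles. So (i) implies (iv). The same
theorem shows that (iv) implies (v).

Suppose that (iii) fails for a cycle of period $q$ through $a$, and let $\omega$
be as in the proof of Theorem~\ref{tm:fatou}. The measure
$\frac1q\sum_{j=0}^{q-1}f^j_*\omega$ is ergodic for $f$, has no atom in $\bP$,
and has exponent $\chi(a)\in(-\infty,0)$. So (v) implies (iii).

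Finally, suppose that more than $2d-2$ cycles have exponent less than $s\le0$.
One of them has no critical point in its immediate basin. By
Theorem~\ref{tm:fatou}, infinitely many cycles have exponent less than $s$. \qed

\begin{remark}
The bound $2d-2$ cannot be lowered in general. There are complex maps of degree
$d$ with $2d-2$ superattracting cycles which are defined over
$\overline{\mathbb Q}$; see for instance \cite{GOV19}. Let $K$ have
characteristic $0$ and residue characteristic $0$ or larger than $d$. No
reduction of such a map is inseparable, so it has exactly $2d-2$ attracting
cycles over $K$.
\end{remark}

\subsection{Critical points with infinite orbit}

\begin{proof}[Proof of Theorem~\ref{tm:tails}]
Replacing $f$ by an iterate, we may assume that the cycle is a fixed point $a$.
The hypothesis is preserved, by the chain rule. We use the notations of
Section~\ref{sec:basin}. For $k\ge1$, let $E_k$ be the finite set of $b\in\cA$
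with $f^k(b)=a$ and $f^{k-1}(b)\ne a$. Set $\Sigma_k:=\sum_{b\in E_k}G(b)$ and
$\Sigma_0:=-\log|\lambda|>0$.

For $b\in\cA\cap\bP$, consider the function $h_b(z):=(f(z)-b)/(z-b)$. By
invariance, $\int\log|h_b|\,\rd\omega=0$. We have $h_a(a)=\lambda$, and
$h_b(a)=1$ for $b\ne a$. Lemma~\ref{lm:jensen} therefore gives
\[\Sigma_0=\sum_{c\in E_1}\deg_cf\cdot G(c),\qquad
G(b)=\sum_{c\in f^{-1}(b)\cap\cA}\deg_cf\cdot G(c)\quad(b\ne a).\]
Summing the second identity over $b\in E_k$, we obtain, for all $k\ge0$,
\[\Sigma_k=\sum_{c\in E_{k+1}}\deg_cf\cdot G(c)
=\Sigma_{k+1}+\sum_{c\in E_{k+1}}(\deg_cf-1)\,G(c).\]
The first equality shows by induction that every $E_k$ is non-empty and that
$\Sigma_k>0$.

In characteristic $0$ we have $m_c=\deg_cf-1$. By hypothesis, all critical points
in $\cA$ belong to $E_1\cup\dots\cup E_k$ for some $k$. Theorem~\ref{tm:basin}
now reads
\[L(f,\omega)=-\Sigma_0+(\Sigma_0-\Sigma_k)=-\Sigma_k<0 .\]
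Theorem~\ref{tm:approx1} yields an inseparable periodic point in $\partial\cA$
and infinitely many attracting cycles with non-zero multiplier.
\end{proof}

The statement on postcritically finite maps in the introduction is the case
$K=\mathbb C_v$. We end with an example showing that basins of Cantor type
without critical points do occur.

\begin{example}
Assume that $K$ has residue characteristic $p>0$. Choose $t\in K$ with
$|p|^{p-1}<|t|^{p+1}<1$, and let
\[f(z):=1+t\Bigl(z^p+\frac1z\Bigr).\]
The annulus $\{|t|<|z|<|t|^{-1/p}\}$ is mapped into the disk $\{|z-1|<1\}$, and
this disk is mapped into $\{|z-1|\le|t|\}$. The disk therefore contains an
attracting fixed point $a$, and $|f'(a)|=|t|$. The immediate basin $\cA$ of $a$
contains the annulus but neither $0$ nor $\infty$. It is not a disk, so it is of
Cantor type.

The critical points are $\infty$ and the solutions of $pz^{p+1}=1$, if there are
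any. These solutions satisfy $|z|>|t|^{-1/(p-1)}$, so their orbits tend to
$\infty$. Thus $\cA$ contains no critical point. By Theorem~\ref{tm:fatou}, for
all large $n$ there are exponentially many points of $\Fix(f^n)$ whose
characteristic exponent is as close to $\log|t|$ as we wish.
\end{example}

\end{document}
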